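\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Dimension subgroups of nilpotent groups and Plotkin's conjecture}
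\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dimension subgroups $D_n(G)$ of a group $G$ are cut out by the powers of the augmentation ideal of $\Z G$. They contain the terms $\gamma_n(G)$ of the lower central series, and since the work of Rips it is known that the inclusion can be strict. Plotkin conjectured in 1973 that the dimension series of a nilpotent group nevertheless reaches the identity in finitely many steps. We prove this conjecture with an explicit bound: $D_m(G)\leq\gamma_{c+1}(G)$ for every group $G$ as soon as $m\geq 9c^{11}16^c$. Hence the two series always have the same intersection, and every nilpotent group embeds in the adjoint group of a nilpotent ring. For the proof we view a finite $p$-group as an extension whose kernel is a Lie ring and whose quotient has bounded exponent, and we replace the section of this extension by a $p$-adic polynomial approximation. The method also reduces Sjogren's bound on the exponent of $D_n(G)/\gamma_n(G)$ from doubly exponential to exponential in $n$.
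\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the extent to which the integral group ring of a group $G$ sees the lower central series $(\gamma_n(G))_{n\geq1}$. Let $\Delta(G)$ be the augmentation ideal of $\Z G$. The \emph{dimension subgroups} of $G$ are
\[
D_n(G)=G\cap\bigl(1+\Delta(G)^n\bigr).
\]
One always has $\gamma_n(G)\leq D_n(G)$, with equality if $n\leq3$ or if $G$ is free. We refer to the monographs \cite{PassiBook,MP} for the classical theory.

Equality was long expected to hold in general, until Rips \cite{Rips} found a finite $2$-group of class $3$ with $D_4(G)\neq1$. Gupta \cite{Gupta} gave counterexamples for every $n\geq4$. Bartholdi and Mikhailov \cite{BM} showed that the quotients $D_n(G)/\gamma_n(G)$ can have $p$-torsion for every prime $p$. In the positive direction, the main general result is due to Sjogren \cite{Sjogren}: the exponent of $D_n(G)/\gamma_n(G)$ divides
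\begin{equation}\label{eq:sjogren}
\prod_{k=1}^{n-2}\lcm(1,\dots,k)^{\binom{n-2}{k}}.
\end{equation}

Sjogren's theorem limits the order of an element of $D_n(G)/\gamma_n(G)$. It does not limit how far down the dimension series such an element can survive. That is the content of the following two problems, which go back to Plotkin \cite{Plotkin}; see also \cite{Hartley} and \cite[Chapter 2]{MP}.
\begin{enumerate}
\item[(P1)] Does every nilpotent group $G$ satisfy $D_m(G)=1$ for some $m$?
\item[(P2)] Does every group $G$ satisfy $\bigcap_nD_n(G)=\bigcap_n\gamma_n(G)$?
\end{enumerate}
The assertion that (P1) has a positive answer is known as \emph{Plotkin's conjecture}. By taking direct products one sees that it is equivalent to the existence of an $m$ depending only on the nilpotency class. It is classical that (P1) holds for nilpotent groups that are torsion-free, finitely generated or of finite exponent. In the last two cases, however, the resulting $m$ grows with the orders of the torsion elements. To our knowledge both problems have remained open.

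We now describe our results and then the idea behind them.

\medskip
\noindent\emph{The dimension series and the lower central series are cofinal.}
Throughout the article we put
\[
m(c)=9\,c^{11}\,16^{c}.
\]

\begin{maintheorem}[Theorem \ref{th:main} and Corollary \ref{cor:omega}]\label{thA}
For every group $G$ and every $c\geq1$,
\[
D_{m(c)}(G)\leq\gamma_{c+1}(G).
\]
In particular, \textup{(P1)} and \textup{(P2)} both have a positive answer.
\end{maintheorem}

The first step of the proof already improves on \eqref{eq:sjogren}.

\begin{maintheorem}[Theorem \ref{th:exponent}]\label{thB}
For every group $G$ and every $n\geq4$, the exponent of $D_n(G)/\gamma_n(G)$ divides
\[
2\prod_{p\leq n-2}p^{\,1+\lfloor\log_p(n-2)\rfloor},
\]
where $p$ runs over primes. In particular, it divides $2\lcm(1,\dots,n-2)^2$.
\end{maintheorem}

For a fixed prime $p$, the $p$-part of this bound grows linearly in $n$, whereas the $p$-part of \eqref{eq:sjogren} grows doubly exponentially.

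\medskip
\noindent\emph{Consequences for nilpotent rings and twisted group rings.}
The adjoint group $1+J$ of a nilpotent ring $J$ is nilpotent. By a theorem of Kaloujnine, so is every group of automorphisms that stabilises a finite series of subgroups of an abelian group. Theorem \ref{thA} gives the converse of both statements. It also shows that every complex twisted group algebra $\C^\alpha[G]$ of a nilpotent group can be defined by a polynomial cocycle, in the sense of Passi \cite{Passi68}.

\begin{maintheorem}[Corollary \ref{cor:ring} and Theorem \ref{th:cocycle}]\label{thC}
Let $G$ be a nilpotent group of class at most $c$.
\begin{enumerate}
\item $G$ embeds in the adjoint group of a ring $J$ with $J^{m(c)}=0$, and $G$ acts faithfully on an abelian group while stabilising a series of length $m(c)$.
\item If $T$ is a divisible abelian group with trivial action, then every class in $H^2(G,T)$ contains a cocycle of degree at most $m(c+1)-2$ in each variable.
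\end{enumerate}
\end{maintheorem}

\medskip
\noindent\emph{Extensions, sections and polynomial maps.}
Our construction bears a resemblance to the approach of Janssens, Jespers and Schnabel \cite{JJS} to the units of $\Z G$. They write $G$ as an extension with kernel $N$, fix a section $\mu$, and map $\Z G$ to twisted group rings of $G/N$ by the generalised transgression maps
\[
n\,\mu(g)\longmapsto\chi(n)\,v_g,
\]
where $\chi$ is an invariant linear character of $N$. We consider an analogue of the coefficient of such a map, namely the function $x\mapsto x\,\mu(xN)^{-1}$, and ask for it to be a polynomial map of small degree. A polynomial map of degree $d$ is constant on $D_{d+1}(G)$, so this is what is needed for (P1). For a finite $p$-group of class $c$ we arrange it in two steps.

(1) For $N$ we take the subgroup generated by all $h$-th powers, where $h\leq c^2$ is a suitable power of $p$. This subgroup need not be abelian. However, the logarithm turns it into an additive group, which takes over the role of the characters $\chi$. This is done in Section \ref{sec:linear}.

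(2) A true section gives a map whose degree can grow with the exponent of $G$, even if $G$ is cyclic (Example \ref{ex:cyclic}). We therefore use a map $\mu$ which is not constant on the cosets of $N$, but which contracts sufficiently small $p$-adic distances. It is obtained by applying one fixed polynomial to each coordinate, in a basis adapted to the relations of $G$. Its degree depends neither on the exponent nor on the number of generators of $G$. This is done in Section \ref{sec:section}.

The tools are classical. Polynomial maps were brought into the subject by Passi \cite{Passi68}. The passage from a subgroup of powers to a Lie ring belongs to Lazard's theory \cite{Lazard54,Lazard65}; compare also \cite{GS}. Quotients of bounded exponent are handled with Jennings' theorem \cite{Jennings}. The approximation of locally constant $p$-adic functions by polynomials goes back to Mahler and Amice \cite{Amice}. What is new is the construction in step (2), and the uniformity that it provides.

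\medskip
\noindent\emph{Notational conventions:}
\begin{enumerate}
\item $\Z_p$ and $\Q_p$ denote the $p$-adic integers and numbers, and $v_p$ is the $p$-adic valuation.
\item Elements $x$ of a group and $a$ of its Lie algebra act on that Lie algebra by $\Ad(x)$ and $\ad(a)$, so that $\Ad(e^a)=\exp(\ad a)$.
\end{enumerate}

\section{Polynomial preliminaries}\label{sec:prelim}

\subsection{Polynomial maps}

\begin{definition}
A map $f$ from a group $G$ to an abelian group $A$ has \emph{degree at most $d$} if its additive extension $\Z G\to A$ vanishes on $\Delta(G)^{d+1}$.
\end{definition}

\begin{lemma}\label{lem:poly}
The following hold.
\begin{enumerate}
\item If $f:G\to A$ has degree at most $d$ and $z\in D_{d+1}(G)$, then $f(z)=f(1)$.
\item If $\pi:\Phi\to G$ is an epimorphism, then $f:G\to A$ has degree at most $d$ if and only if $f\circ\pi$ has.
\item If $f_1,\dots,f_k:G\to\Q_p$ have degree at most $d$ and $B\in\Q_p[t_1,\dots,t_k]$ has total degree at most $l$, then $B(f_1,\dots,f_k)$ has degree at most $dl$.
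\item If $\Phi$ is a free group of finite rank, then every map $\Phi\to\F_p$ of degree at most $d$ is the reduction of a map $\Phi\to\Z$ of degree at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are immediate. For (3), the diagonal ring homomorphism $\Z G\to\Z G\otimes\Z G$ sends $g-1$ to $(g-1)\otimes g+1\otimes(g-1)$. Writing $\Delta=\Delta(G)$, it therefore sends $\Delta^{a+b+1}$ into $\Delta^{a+1}\otimes\Z G+\Z G\otimes\Delta^{b+1}$. So a product of maps of degrees at most $a$ and $b$ has degree at most $a+b$. Part (4) holds because $\Z\Phi/\Delta(\Phi)^{d+1}$ is a truncated free associative ring, and hence a free abelian group.
\end{proof}

We will use the following form of Jennings' theorem \cite{Jennings}. The formula for $P_i$ is due to Lazard \cite{Lazard54}. The freedom in the ordering follows from Quillen's description \cite{Quillen} of the associated graded ring as a restricted enveloping algebra.

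\begin{theorem}[Jennings]\label{th:jennings}
Let $P$ be a finite $p$-group, $I$ the augmentation ideal of $\F_pP$ and $P_i=P\cap(1+I^i)$. Then $P_i=\prod_{jp^k\geq i}\gamma_j(P)^{p^k}$ and each $P_i/P_{i+1}$ is elementary abelian. For each $i$ choose elements of $P_i$, said to have weight $i$, that form a basis of $P_i/P_{i+1}$. List all these elements in any order as $y_1,\dots,y_l$, with weights $w_1,\dots,w_l$. Then, for every $i\geq0$, the products
\[
(y_1-1)^{k_1}\cdots(y_l-1)^{k_l}\qquad\text{with }0\leq k_j<p\text{ and }\textstyle\sum_jk_jw_j\geq i
\]
form a basis of $I^i$.
\end{theorem}

\subsection{Reduction to small primes}

\begin{lemma}\label{lem:reduction}
Let $G$ be nilpotent of class at most $c$, let $m\geq c+1$, and let $z\in D_m(G)$ and $b\in\Z$ satisfy $z^b\neq1$. Then there are a prime $p\leq c-1$, a finite $p$-group $G_0$ of class at most $c$ and an element $z_0\in D_m(G_0)$ with $z_0^b\neq1$.
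\end{lemma}

\begin{proof}
The relation $z-1\in\Delta(G)^m$ involves finitely many elements, so we may assume that $G$ is finitely generated. Then $G$ is residually finite, and its finite quotients are direct products of their Sylow subgroups. Hence $z^b$ has a non-trivial image in some finite $p$-group quotient $G_0$. Let $z_0$ be the image of $z$. Since $D_{c+1}(G_0)\neq1=\gamma_{c+1}(G_0)$, Sjogren's bound \eqref{eq:sjogren} gives $p\leq c-1$.
\end{proof}

\subsection{Free nilpotent pro-$p$ groups}

Let $\Phi$ be the free group on $x_1,\dots,x_r$ and let $\g$ be the free nilpotent Lie algebra of class $c$ over $\Q_p$ on $X_1,\dots,X_r$. The set $\exp\g=\{e^a\mid a\in\g\}$ is a group under the Baker--Campbell--Hausdorff formula
\[
\log(e^ae^b)=a+b+\sum_{j=2}^cH_j(a,b).
\]
By \cite[Chapter II, \S8.1]{Bourbaki}, the term $H_j(a,b)$ is a $\Z_p$-linear combination of the elements
\begin{equation}\label{eq:bch}
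p^{-\lfloor(j-1)/(p-1)\rfloor}\,\ad(u_1)\cdots\ad(u_{j-2})\,[a,b],\qquad u_i\in\{a,b\}.
\end{equation}
Let $x\mapsto\dot x$ be the homomorphism $\Phi\to\exp\g$ with $\dot x_i=e^{X_i}$, and let $F$ be the closure of its image. It is standard that $F$ is the pro-$p$ completion of $\Phi/\gamma_{c+1}(\Phi)$: its elements are the ordered products of the basic commutators with exponents in $\Z_p$, see \cite{Hall}. Thus, for $r$ large enough, any given finite $p$-group of class at most $c$ is the quotient of $F$ by an open normal subgroup.

\begin{lemma}\label{lem:log}
The map $\Phi\to\g$, $x\mapsto\log\dot x$, has degree at most $c$.
\end{lemma}

\begin{proof}
Realise $\g$ and $\exp\g$ inside the algebra $\mathcal A$ obtained from $\Q_p\langle X_1,\dots,X_r\rangle$ by killing all monomials of degree greater than $c$. By the Poincar\'e--Birkhoff--Witt theorem, the free associative algebra is the direct sum, over $k\geq0$, of the subspaces spanned by the $k$-th powers of Lie elements. These subspaces are graded. Projection onto the summand $k=1$ therefore induces a linear map $\mathcal A\to\g$ that sends $e^a$ to $a$ for all $a\in\g$. It remains to note that $\Delta(\Phi)^{c+1}$ maps to zero in $\mathcal A$.
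\end{proof}

\noindent\emph{Standing assumptions:} In the constructions of Sections \ref{sec:linear}--\ref{sec:main} we fix $c\geq3$ and a prime $p\leq c-1$. We let $\varepsilon=1$ if $p$ is odd and $\varepsilon=2$ if $p=2$, and we put
\[
\lambda=\lfloor\log_p(c-1)\rfloor,\qquad
\kappa=\Bigl\lfloor\frac{c-1}{p-1}\Bigr\rfloor,\qquad
h=p^{\lambda+\varepsilon},\qquad
q=p^{2\kappa},\qquad
Q=hq=p^\nu.
\]
None of these numbers depends on the rank $r$.

\section{Linearising the kernel and the exponent of dimension quotients}\label{sec:linear}

Let $N$ be the closed subgroup of $F$ generated by all $h$-th powers. Inside $N$, the cosets of a normal subgroup of $F$ are additive cosets.

\begin{proposition}\label{prop:linear}
Let $S$ be a closed normal subgroup of $F$ contained in $N$. Then $M=\log S$ is a finitely generated $\Z_p$-submodule of $\g$, and
\begin{equation}\label{eq:cosets}
\log(Sy)=\log y+M\qquad\text{for all }y\in N.
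\end{equation}
Moreover, $\exp(p^iM)$ is a closed normal subgroup of $F$ for every $i\geq0$.
\end{proposition}

\begin{proof}
For the moment let $M$ denote the $\Z_p$-span of $\log S$. It is finitely generated because $S$ is compact, and it is invariant under $\Ad(F)$. For $x\in F$ we have $(\Ad(x)-1)^c=0$, and so
\[
\Ad(x^h)=1+\sum_{j=1}^{c-1}\binom hj(\Ad(x)-1)^j.
\]
Here $v_p\binom hj=\lambda+\varepsilon-v_p(j)\geq\varepsilon$. Thus $N$ acts trivially on $M/p^\varepsilon M$. Since $\ad(\log y)=\log\Ad(y)$, it follows that
\begin{equation}\label{eq:small}
[\log y,M]\subseteq p^\varepsilon M\qquad\text{for all }y\in N.
\end{equation}
For $j\geq2$ one has $\varepsilon(j-1)-\lfloor(j-1)/(p-1)\rfloor\geq1$. Hence \eqref{eq:bch} and \eqref{eq:small} give
\begin{equation}\label{eq:cong}
\log(s^{p^i}y)\equiv p^i\log s+\log y\pmod{p^{i+1}M}
\end{equation}
for all $s\in S$, $y\in N$ and $i\geq0$. In particular $\log(Sy)\subseteq\log y+M$.

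Conversely, let $u\in\log y+M$. We construct elements $s_i\in S$ with $\log(s_iy)\equiv u\pmod{p^iM}$, starting from $s_0=1$. Given $s_i$, there are $t_1,\dots,t_k\in S$ with
\[
u-\log(s_iy)\equiv p^i(\log t_1+\dots+\log t_k)\pmod{p^{i+1}M}.
\]
By \eqref{eq:cong} we can take $s_{i+1}=t_1^{p^i}\cdots t_k^{p^i}s_i$. As $\log(Sy)$ is closed, it contains $u$. This proves \eqref{eq:cosets}, and the case $y=1$ shows that $M=\log S$.

Finally, $\exp(p^iM)=\{s^{p^i}\mid s\in S\}$ is a closed set that is stable under inversion and conjugation. By \eqref{eq:cong} it is stable under multiplication.
\end{proof}

From now on we write $\Lambda=\log N$. This is a lattice in $\g$, and $h\log x\in\Lambda$ for all $x\in F$. We can already prove Theorem \ref{thB}.

\begin{theorem}\label{th:exponent}
If $G$ is a finite $p$-group of class at most $c$, then $z^h=1$ for all $z\in D_{c+1}(G)$. Consequently, Theorem \ref{thB} holds.
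\end{theorem}

\begin{proof}
Write $G=F/R$ and let $M=\log(R\cap N)$. If $Rx=Ry$, then $x^h$ and $y^h$ lie in $N$ and in the same coset of $R\cap N$. By \eqref{eq:cosets}, the map
\[
G\to\Lambda/M,\qquad Rx\mapsto h\log x+M,
\]
is therefore well defined. It has degree at most $c$ by Lemmas \ref{lem:log} and \ref{lem:poly}(2). If $z=Rx\in D_{c+1}(G)$, we conclude that $h\log x\in M$, so $x^h\in R$.

For Theorem \ref{thB}, let $b$ be the number in its statement and $c=n-1$. For each prime $p\leq c-1$ the $p$-part of $b$ is $h$. So the claim follows from Lemma \ref{lem:reduction}, applied to $G/\gamma_n(G)$.
\end{proof}

The power map cannot detect elements of order dividing $h$. To go further we need to control the cosets $Sx$ for $x$ outside $N$. They are still additive up to a bounded factor.

\begin{lemma}\label{lem:distortion}
Let $S$ and $M$ be as in Proposition \ref{prop:linear}. For every $x\in F$,
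\[
\log x+qM\ \subseteq\ \log(Sx)\ \subseteq\ \log x+h^{-1}M.
\]
\end{lemma}

\begin{proof}
If $y\in Sx$, then $y^h\in Sx^h$. So $h\log y-h\log x\in M$ by \eqref{eq:cosets}, which gives the second inclusion.

For the first inclusion, we claim that
\begin{equation}\label{eq:ads}
\ad(u_1)\cdots\ad(u_j)\,M\subseteq p^{-\kappa}M\qquad\text{for all }u_1,\dots,u_j\in\log F.
\end{equation}
Expand $\ad(u_i)=\sum_{k\geq1}(-1)^{k-1}(\Ad(e^{u_i})-1)^k/k$. Each operator $\Ad(e^{u_i})-1$ preserves $M$, and a product of $c$ such operators is zero. The denominators that occur are thus of the form $k_1\cdots k_j$ with $k_1+\dots+k_j\leq c-1$. They divide $(c-1)!$, and $v_p((c-1)!)\leq\kappa$. This proves \eqref{eq:ads}.

Now let $a=\log x$ and $w\in qM$. Note that $w\in\log F$. We have
\[
\log(e^{a+w}e^{-a})=w+\sum_{j=2}^cH_j(a+w,-a)\qquad\text{and}\qquad[a+w,-a]=[a,w].
\]
By \eqref{eq:bch}, each $H_j(a+w,-a)$ is a $\Z_p$-linear combination of elements $p^{-\kappa}\ad(u_1)\cdots\ad(u_{j-1})w$ with $u_i\in\{a,w\}$. By \eqref{eq:ads} these lie in $p^{-2\kappa}qM=M$. Hence $e^{a+w}x^{-1}\in\exp M=S$.
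\end{proof}

\section{A polynomial substitute for a section}\label{sec:section}

The following example shows both the difficulty and the way around it.

\begin{example}\label{ex:cyclic}
Let $G=\Z/2^a\Z$ with $a\geq2$, viewed as an extension of $\Z/2\Z$ by $2G$. The section with values $0$ and $1$ gives the map $G\to2G$, $x\mapsto x-\frac{1-(-1)^x}2$. For $k\geq2$ its $k$-th difference is $\pm2^{k-1}$, so this map has degree exactly $a$. Now replace the section by $x\mapsto x^2$. The map $x\mapsto x-x^2$ has degree at most $2$ for every $a$. It still takes values in $2G$, and it vanishes at no non-zero element of $2G$.
\end{example}

\subsection{A contracting polynomial}

Put $K=2\nu$, so that $p^K=Q^2$. We use the polynomial
\[
\iota(t)=\sum_{i=K}^{2K-1}\binom{2K-1}{i}t^i(1-t)^{2K-1-i}\in\Z[t],
\]
which is familiar from the lifting of idempotents. It has degree less than $4\nu$, it is divisible by $t^K$, and $1-\iota(t)$ is divisible by $(1-t)^K$. Hence, in any commutative ring and for $\delta\in\{0,1\}$,
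\begin{equation}\label{eq:iota}
t\equiv\delta\pmod p\quad\Longrightarrow\quad\iota(t)\equiv\delta\pmod{Q^2}.
\end{equation}

\begin{lemma}\label{lem:theta}
There is a polynomial $\theta\in\Q[t]$ of degree less than $4\nu Q$, with $\theta(0)=0$, such that for all $t,t'\in\Z_p$:
\begin{enumerate}
\item $\theta(t)\in t+Q\Z_p$;
\item if $t'-t\in Q\Z_p$, then $\theta(t')-\theta(t)\in Q(t'-t)\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
All indices below run over $\{0,\dots,Q-1\}$. Let $E_j(t)=\prod_{i\neq j}\frac{t-i}{j-i}$ be the Lagrange polynomials and let $u$ be an indeterminate. For $i\neq j$ we have $Q/(j-i)\in p\Z_p$, and therefore
\[
E_j(j+Qu)=\prod_{i\neq j}\Bigl(1+\frac{Qu}{j-i}\Bigr)\in1+p\Z_p[u].
\]
For $k\neq j$ we have
\[
E_j(k+Qu)=\frac{Qu}{k-j}\cdot\frac{\prod_{i\neq k}(k-i)}{\prod_{i\neq j}(j-i)}\cdot\prod_{i\neq j,k}\Bigl(1+\frac{Qu}{k-i}\Bigr)\in p\Z_p[u].
\]
Indeed, the middle factor is a unit, because its numerator and its denominator are both products over a full set of non-zero residues modulo $Q$.

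Define $\theta(t)=\sum_jj\,\iota(E_j(t))$. Then $\theta(0)=0$, and by \eqref{eq:iota}
\[
\theta(k+Qu)\in k+Q^2\Z_p[u]\qquad\text{for every }k.
\]
This gives (1). If $t=k+Qu$ and $t'=k+Qu'$ with $u,u'\in\Z_p$, it also gives $\theta(t')-\theta(t)\in Q^2(u'-u)\Z_p$, which is (2).
\end{proof}

\subsection{Choosing lifts}

For the rest of this section we fix a finite $p$-group $G=F/R$. We put
\[
N_0=\exp(Q\Lambda),\qquad S=R\cap N_0,\qquad M=\log S\subseteq Q\Lambda.
\]
By Proposition \ref{prop:linear}, $N_0$ and $S$ are closed normal subgroups of $F$, and $M$ is a submodule of $\Lambda$.

The polynomial $\theta$ only contracts distances that are already small. We will therefore have to work in $F/S$ rather than in $F/R$. The next result allows us to lift from the latter to the former.

\begin{proposition}\label{prop:lift}
There is a map $\tau:\Phi\to F$ such that:
\begin{enumerate}
\item $\tau(x)\in R\dot x$ for all $x\in\Phi$;
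\item the coset $S\tau(x)$ depends only on $R\dot x$, and $\tau(1)\in S$;
\item $\log\tau:\Phi\to\g$ has degree at most $4\nu c^2hQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $P=F/N_0$ has exponent dividing $hQ$, because $h\log F\subseteq\Lambda$. It is nilpotent and topologically finitely generated, so it is a finite $p$-group. We use the notation of Theorem \ref{th:jennings}. By the formula for $P_i$, all weights are at most $chQ/p$.

Let $\overline R$ be the image of $R$ in $P$. For each $i$, choose elements of $\overline R\cap P_i$ that form a basis of $(\overline R\cap P_i)P_{i+1}/P_{i+1}$, and extend them to a basis of $P_i/P_{i+1}$. List the chosen elements of $\overline R$ first, as $y_1,\dots,y_a$, and the others as $y_{a+1},\dots,y_l$. Then $|\overline R|=p^a$ and $|P|=p^l$. By Theorem \ref{th:jennings}, each $g\in P$ can be written uniquely as
\[
g=y_1^{\alpha_1(g)}\cdots y_l^{\alpha_l(g)}\qquad\text{with }0\leq\alpha_i(g)<p.
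\]
The products of the first $a$ factors exhaust $\overline R$. Hence the product of the remaining factors depends only on the coset $\overline Rg$.

Expand $g$ in the basis of $\F_pP$ given by Theorem \ref{th:jennings}. For $0\leq k<p$, the coefficient of $(y_i-1)^k$ is $\binom{\alpha_i(g)}k$. So $g\mapsto\binom{\alpha_i(g)}k\in\F_p$ has degree at most $kw_i$. The indicator function of $\{g\mid\alpha_i(g)=k\}$ is an $\F_p$-linear combination of such maps, and so it has degree at most $(p-1)w_i<chQ$. By Lemma \ref{lem:poly}(2) and (4), its pullback to $\Phi$ is the reduction of a map $f_{ik}:\Phi\to\Z$ of degree at most $chQ$. Put
\[
\beta_i=\sum_{k=0}^{p-1}k\,\iota(f_{ik}):\Phi\to\Z.
\]
This map has degree at most $4\nu chQ$. By \eqref{eq:iota}, $\beta_i(x)\equiv\alpha_i(\dot xN_0)\pmod{Q^2}$.

Choose preimages $\rho_1,\dots,\rho_a\in R$ of $y_1,\dots,y_a$ and define
\[
\tau(x)=\bigl(\rho_1^{\beta_1(x)}\cdots\rho_a^{\beta_a(x)}\bigr)^{-1}\dot x.
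\]
Property (1) is clear. Since $hQ$ divides $Q^2$, the image of $\tau(x)$ in $P$ is $y_{a+1}^{\alpha_{a+1}(g)}\cdots y_l^{\alpha_l(g)}$, where $g=\dot xN_0$. This image depends only on $R\dot x$, and it is trivial for $x=1$. Together with (1) and $S=R\cap N_0$, this gives (2).

Finally, by the Baker--Campbell--Hausdorff formula, $\log\tau(x)$ is a Lie polynomial of degree at most $c$ in the elements $\beta_i(x)\log\rho_i$ and $\log\dot x$. So (3) follows from Lemmas \ref{lem:log} and \ref{lem:poly}(3).
\end{proof}

\subsection{The approximate section}

By the elementary divisor theorem, there are a $\Z_p$-basis $b_1,\dots,b_k$ of $\Lambda$ and elements $d_1,\dots,d_k\in Q\Z_p$ such that $M=\bigoplus_id_i\Z_pb_i$. For $y\in F$ define $t_i(y)\in\Z_p$ by $h\log y=\sum_it_i(y)b_i$, and put
\begin{equation}\label{eq:mu}
\mu(y)=\exp\Bigl(h^{-1}\sum_i\theta\bigl(t_i(y)\bigr)\,b_i\Bigr).
\end{equation}
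Note that $\mu(1)=1$. The point of this choice of basis is that $M$ is preserved by every diagonal matrix over $\Z_p$, however different the valuations of the $d_i$ may be.

\begin{proposition}\label{prop:section}
For all $y,y'\in F$ the following hold.
\begin{enumerate}
\item $\mu(y)\in Ny$. In particular, $\mu(y)\in F$.
\item If $y'\in Sy$, then $\mu(y')\in S\mu(y)$.
\item If $h\log y\in Q\Lambda$ and $\mu(y)\in Sy$, then $y\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{lem:theta}(1), $\log\mu(y)-\log y\in h^{-1}Q\Lambda=q\Lambda$. Now apply the first inclusion of Lemma \ref{lem:distortion} to the normal subgroup $N$.

(2) By the second inclusion of Lemma \ref{lem:distortion}, $h\log y'-h\log y\in M$. That is, $t_i(y')-t_i(y)\in d_i\Z_p\subseteq Q\Z_p$ for all $i$. Lemma \ref{lem:theta}(2) then gives $\theta(t_i(y'))-\theta(t_i(y))\in Qd_i\Z_p$, and so
\[
\log\mu(y')-\log\mu(y)\in h^{-1}QM=qM.
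\]
Since $\mu(y)\in F$, the first inclusion of Lemma \ref{lem:distortion} yields $\mu(y')\in S\mu(y)$.

(3) We have $\log y\in q\Lambda$, so $y\in N$. By \eqref{eq:cosets}, $\log y-\log\mu(y)\in M$. On the other hand, $t_i(y)\in Q\Z_p$ and $\theta(0)=0$. So Lemma \ref{lem:theta}(2) gives $\theta(t_i(y))=Qu_it_i(y)$ for some $u_i\in\Z_p$. Therefore
\[
(1-Qu_i)\,h^{-1}t_i(y)\in d_i\Z_p\qquad\text{for all }i.
\]
As $1-Qu_i$ is a unit, $\log y\in M$.
\end{proof}

\section{When does the dimension series terminate?}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{th:main}
If $G$ is a nilpotent group of class at most $c$, then $D_{m(c)}(G)=1$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:reduction} we may assume that $G$ is a finite $p$-group with $p\leq c-1$. Write $G=F/R$ and keep the notation of Section \ref{sec:section}. For $x\in\Phi$, with $y=\tau(x)$, define
\[
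\psi(x)=h\log y+Q\Lambda\ \in\ \Lambda/Q\Lambda,
\qquad
\varphi(x)=\log\bigl(y\,\mu(y)^{-1}\bigr)+M\ \in\ \Lambda/M.
\]
The second definition makes sense by Proposition \ref{prop:section}(1).

\medskip
\noindent\emph{Claim 1:} The maps $\psi$ and $\varphi$ factor through $G$, and $\psi(1)=0$ and $\varphi(1)=0$.

\medskip
By Proposition \ref{prop:lift}(2), it is enough to show that both expressions depend only on the coset $Sy$, since they clearly vanish for $y=1$. Let $y'\in Sy$. Lemma \ref{lem:distortion} gives $h\log y'-h\log y\in M\subseteq Q\Lambda$, which settles the case of $\psi$. By Proposition \ref{prop:section}(2) and the normality of $S$, the elements $y'\mu(y')^{-1}$ and $y\mu(y)^{-1}$ of $N$ lie in the same coset of $S$. By \eqref{eq:cosets}, their logarithms agree modulo $M$.

\medskip
\noindent\emph{Claim 2:} The maps $\psi$ and $\varphi$ have degree less than $m(c)$.

\medskip
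By \eqref{eq:mu} and the Baker--Campbell--Hausdorff formula, the coordinates of $\log(y\mu(y)^{-1})$ are polynomials of total degree at most $4\nu cQ$ in the coordinates of $\log y$. By Proposition \ref{prop:lift}(3) and Lemma \ref{lem:poly}(3), both maps therefore have degree at most
\[
d=4\nu cQ\cdot4\nu c^2hQ=16\,\nu^2c^3h^3q^2.
\]
It remains to estimate $d$. We have $h\leq(c-1)^2$ if $p$ is odd and $h\leq4(c-1)$ if $p=2$, so $h\leq c^2$ in both cases. Since $p\leq2^{p-1}$, we have $p^\kappa\leq2^{c-1}$, and so $q^2\leq16^{c-1}$. Finally, $1+\lambda(p-1)\leq p^\lambda\leq c-1$ gives $\lambda\leq\kappa$, and so $\nu=\lambda+\varepsilon+2\kappa<3c$. Altogether $d<9c^{11}16^c=m(c)$.

\medskip
Now let $z\in D_{m(c)}(G)$. Choose $x\in\Phi$ with $z=R\dot x$ and put $y=\tau(x)$. By the two claims and Lemma \ref{lem:poly}(1) and (2), we have $\psi(x)=0$ and $\varphi(x)=0$. This says that $h\log y\in Q\Lambda$ and $\mu(y)\in Sy$. Proposition \ref{prop:section}(3) gives $y\in S\leq R$. Since $z=Ry$ by Proposition \ref{prop:lift}(1), we conclude that $z=1$.
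\end{proof}

This answers (P1). The remaining assertions of Theorem \ref{thA} follow at once.

\begin{corollary}\label{cor:omega}
For every group $G$ and every $c\geq1$ we have $D_{m(c)}(G)\leq\gamma_{c+1}(G)$. In particular, $\bigcap_nD_n(G)=\bigcap_n\gamma_n(G)$.
\end{corollary}

\begin{proof}
The image of $D_{m(c)}(G)$ in $G/\gamma_{c+1}(G)$ lies in $D_{m(c)}(G/\gamma_{c+1}(G))$, which is trivial. The second statement follows because $\gamma_n(G)\leq D_n(G)$ for all $n$.
\end{proof}

Let $f(c)$ be the least integer such that $D_{f(c)}(G)=1$ for all nilpotent groups $G$ of class at most $c$. Our bound on $f(c)$ is exponential only because of the factor $q$. This factor comes from the first inclusion in Lemma \ref{lem:distortion}, and all other parameters of the proof are polynomial in $c$.

\begin{question}
Is $f(c)$ bounded by a polynomial in $c$?
\end{question}

\section{Applications to nilpotent rings and twisted group rings}\label{sec:applications}

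We finish by proving Theorem \ref{thC}.

\begin{corollary}\label{cor:ring}
Let $G$ be nilpotent of class at most $c$ and put $m=m(c)$. Then $G$ embeds in the adjoint group of a ring $J$ with $J^m=0$. Moreover, $G$ acts faithfully on an abelian group while stabilising a series of length $m$.
\end{corollary}

\begin{proof}
Take $J=\Delta(G)/\Delta(G)^m$. The natural homomorphism $G\to1+J$ has kernel $D_m(G)=1$. For the same reason $G$ acts faithfully on $\Z G/\Delta(G)^m$. It acts trivially on each factor $\Delta(G)^i/\Delta(G)^{i+1}$ with $0\leq i<m$.
\end{proof}

Let $T$ be an abelian group with trivial $G$-action. A cocycle $\alpha\in Z^2(G,T)$ has \emph{degree at most $d$ in each variable} if all the maps $\alpha(g,\cdot)$ and $\alpha(\cdot,g)$ have degree at most $d$. The link between such cocycles and dimension subgroups is due to Passi \cite{Passi68}, and the last paragraph of the next proof follows his method. Taking $T=\C^*$ covers all complex twisted group algebras of nilpotent groups.

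\begin{theorem}\label{th:cocycle}
Let $G$ be nilpotent of class at most $c$ and let $T$ be a divisible abelian group with trivial $G$-action. Then every class in $H^2(G,T)$ contains a cocycle of degree at most $m(c+1)-2$ in each variable.
\end{theorem}

\begin{proof}
Put $m=m(c+1)$. Let $1\to T\to\Gamma\to G\to1$ be the central extension associated with the given class. The group $\Gamma$ has class at most $c+1$. Consider the ideal
\[
I=\Delta(\Gamma)^m+\Delta(T)\Delta(\Gamma).
\]

\noindent\emph{Claim:} $T\cap(1+I)=1$.

\medskip
Suppose not. As in the proof of Lemma \ref{lem:reduction}, we pass to a finitely generated subgroup and then to a finite quotient. We obtain a finite $p$-group $\Gamma_0$ of class at most $c+1$, a central subgroup $T_0$, and an element $1\neq t_0\in T_0$ with
\[
t_0-1\in\Delta(\Gamma_0)^m+\Delta(T_0)\Delta(\Gamma_0).
\]
Embed $T_0$ in a divisible abelian $p$-group $T_1$, and let $\Gamma_1$ be the central product of $\Gamma_0$ and $T_1$ over $T_0$. It contains $\Gamma_0$ and has class at most $c+1$.

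Let $g\in\Gamma_0$ and $t\in T_0$. If $g$ has order $p^j$, then $p^j(g-1)\in(g-1)^2\Z\langle g\rangle$. Hence $p^a(g-1)\in\Delta(\Gamma_1)^m$ for some $a$. Write $t=u^{p^b}$ with $u\in T_1$ and $b$ large. The binomial expansion in powers of $u-1$ shows that $t-1\in p^a\Z\Gamma_1+\Delta(\Gamma_1)^m$. Thus $(t-1)(g-1)\in\Delta(\Gamma_1)^m$. It follows that $t_0\in D_m(\Gamma_1)$, which contradicts Theorem \ref{th:main}. This proves the claim.

\medskip
By the claim, $t\mapsto t-1+I$ is an injective homomorphism $T\to\Delta(\Gamma)/I$. Since $T$ is divisible, there is a homomorphism $\eta:\Delta(\Gamma)\to T$ that vanishes on $I$ and satisfies $\eta(t-1)=t$ for $t\in T$. Writing $T$ additively, we have $\eta(tx-1)=t+\eta(x-1)$ for $t\in T$ and $x\in\Gamma$. So each $g\in G$ has a unique preimage $s(g)\in\Gamma$ with $\eta(s(g)-1)=0$. The cocycle of the section $s$ is
\[
\alpha(g,g')=\eta\bigl(s(g)s(g')-1\bigr)=\eta\bigl((s(g)-1)(s(g')-1)\bigr).
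\]
Because $T$ is central and $\eta$ vanishes on $\Delta(T)\Delta(\Gamma)$, the last expression does not change if $s(g)$ or $s(g')$ is replaced by another preimage. Because $\eta$ vanishes on $\Delta(\Gamma)^m$, it has degree at most $m-2$ in each variable.
\end{proof}

\end{document}
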